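\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\dx}{\mathrm{d}x}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Irrationality and Moments of Elliptic Integrals]{Irrationality and Moments of Products of Elliptic Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integrals of $K'^2$ and $E'^2$ over the unit interval have an irrational quotient, and we give an effective irrationality measure. Equivalently, the real period and the real quasiperiod of the newform of weight 4 and level 8 are linearly independent over $\Q$. It follows that every rational linear relation among the even moments of $K'^2$, $K'E'$ and $E'^2$ comes from integration by parts, and that at most one moment of $K^2$ is rational.
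\end{abstract}

\maketitle

\noindent{\footnotesize {\bf 2020 AMS Classification Numbers}: Primary 11J72; Secondary 11F67, 11J82, 33C75, 60G50.}

\medskip

\section{Motivation and general approach}

Let $K(x)$ and $E(x)$ be the complete elliptic integrals of modulus $x$. A prime on $K$ or $E$ means evaluation at the complementary modulus $\sqrt{1-x^2}$. Our subject is the arithmetic nature of the following moments.

\begin{dfn} For integers $n \ge 0$,
\[ A_n = \int_0^1 x^n K'(x)^2 \, \dx, \quad B_n = \int_0^1 x^n K'(x)E'(x) \, \dx, \quad C_n = \int_0^1 x^n E'(x)^2 \, \dx. \]
\end{dfn}

Wan (\cite{wan}) showed that the odd moments lie in $\Q + \Q\,\zeta(3)$, so the linear relations among them are decided by Ap\'ery's theorem (\cite{apery}). He expressed the even moments as $_7F_6$'s, and proved many of the relations found in Bailey's computer searches (\cite{combat}). These tables of relations are believed to be complete. To prove that nothing is missing from them, however, one needs an irrationality theorem for the even moments. We prove such a theorem here.

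\begin{thm} \label{main}
The number
\[ \frac{C_0}{A_0} = \int_0^1 E'(x)^2 \, \dx \bigg/ \int_0^1 K'(x)^2 \, \dx = 0.2218305\ldots \]
is irrational. More precisely, there is an effectively computable $N_0$ such that
\[ \left| \frac{C_0}{A_0} - \frac MN \right| > N^{-500} \]
for all integers $M$ and $N$ with $N \ge N_0$.
\end{thm}

Since \cite{wan}, many moments of elliptic integrals have been evaluated, often as critical $L$-values of modular forms (\cite{rwz}, \cite{zhou}). The form relevant to us is
\[ f(\tau) = \eta(2\tau)^4\eta(4\tau)^4, \]
the newform of weight 4 and level 8, which does not have complex multiplication. Its real period is $\omega_+ = 8L(f,3) = A_0$, and it also has a real quasiperiod $\eta_+ = -261.3739\ldots$ (\cite{gz}, \cite{bksz}). Cohen and Zudilin (\cite{cz}, Section 3) found that when the index in Ap\'ery's continued fraction for $\zeta(3)$ is shifted by $\frac12$, the result is
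\begin{equation} \label{cf}
\xi := \cfrac{1}{284 - \cfrac{3^6}{2200 - \cfrac{5^6}{7380 - \cdots}}} = -7 - \frac{3\,\eta_+}{16\,\omega_+},
\end{equation}
where the $s$th partial denominator is $4s(68s^2+3)$. We shall see that $\xi = 2 - 9C_0/A_0$. Hence Theorem \ref{main} gives:

\begin{thm} \label{modular}
The quotient $\eta_+/\omega_+$ for the newform $\eta(2\tau)^4\eta(4\tau)^4$ is irrational.
\end{thm}

For a rational newform of weight 2, the corresponding quotient is transcendental by Schneider's theorem on elliptic curves. In the presence of complex multiplication one can appeal to Chudnovsky's theorem. We know of no earlier irrationality proof for such a quotient outside these two situations. The closest result on cusp forms seems to be that of Beukers (\cite{beu2}), who showed that at least one of two numbers built from critical values of the weight 4 newform of level 6 is irrational.

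The continued fraction (\ref{cf}) does not prove Theorem \ref{modular} by itself. Throughout, let
\[ \lambda = (1+\sqrt2)^4, \qquad \log \lambda = 3.525494\ldots . \]
The linear forms attached to (\ref{cf}) decay like $\lambda^{-s}$, as Ap\'ery's do, but the known bound for their denominators is $e^{6s+o(s)}$ in place of $e^{3s+o(s)}$. It is noted in \cite{cz} that the Rhin--Viola group does not close this gap.

We work instead with a $2h \times 2h$ determinant, which tests whether the ratio of consecutive linear forms can be interpolated by a rational function of $s$. The decay and the denominators just mentioned contribute $(12 - 2\log\lambda)h^2 = 4.949\ldots h^2$ to the logarithm of its numerator. Against this we have three savings:

\begin{enumerate}
\item Use the $2$-adic smoothness of the solutions in $s$, saving $\frac{13}{8}\log 2 \cdot h^2$ (Sections \ref{arith} and \ref{lower}).
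\item Group the rows into residue classes modulo each odd prime, saving $\frac{71}{105}h^2$ (Section \ref{lower}).
\item Extend the continued fraction to complex $s$, saving $(1+\log\frac{19}2)h^2$ (Section \ref{upper}).
\end{enumerate}

The savings add up to $5.053\ldots h^2$, which is enough. The consequences for moments are drawn in Section \ref{parts}.

Several ideas behind this approach are due to others. Weighing the real size of a determinant against its $p$-adic sizes is the method of the Borel--Dwork rationality criterion (\cite{dwork}). Zudilin (\cite{zud}) used Hankel determinants to obtain irrationality from linear forms which are not small enough on their own. Pr\'evost (\cite{prevost}) applied rational approximation in the index to the tail of a zeta series. Fauzan's recent work on $\zeta(5)$ (\cite{fauzan}) uses Hankel determinants of such tails, estimated one prime at a time, and it is the nearest model for our argument; a related determinant method is used for Catalan's constant in \cite{catalan}. The use of $p$-adic overconvergence in irrationality proofs appears in \cite{calegari}, and it is combined with analytic continuation in the holonomy bounds of Calegari, Dimitrov and Tang (\cite{cdt}, \cite{cdt2}). We use none of the results of these papers.

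\section{Two complementary elliptic integrals} \label{two}

We begin with Beukers' integral (\cite{beu1}),
\[ J(\nu) = \int_0^1\!\!\int_0^1\!\!\int_0^1 \left( \frac{x(1-x)y(1-y)z(1-z)}{1-(1-xy)z} \right)^{\nu} \frac{\dx\,\dd y\,\dd z}{1-(1-xy)z}. \]
Two classical facts about it are needed (see \cite{beu1}, \cite{fischler}). The fraction in parentheses is at most $1/\lambda$, and for integers $\nu \ge 1$ we have Ap\'ery's recurrence
\begin{equation} \label{aprec}
(\nu+1)^3 J(\nu+1) - (2\nu+1)(17\nu^2+17\nu+5)J(\nu) + \nu^3 J(\nu-1) = 0.
\end{equation}

To bring in elliptic integrals, substitute $y = k^2/x$ and then $x = 1-(1-k^2)z_1$. The integrals over $z$ and $z_1$ become equal, and so
\begin{equation} \label{single}
J(\nu) = 2\int_0^1 \bigl(k(1-k^2)\bigr)^{2\nu+1} I_\nu(k)^2 \, \dd k, \qquad I_\nu(k) = \int_0^1 \frac{z^\nu(1-z)^\nu \, \dd z}{(1-(1-k^2)z)^{\nu+1}}.
\end{equation}
Since $I_{-1/2} = 2K'$, we recover the evaluation $J(-\frac12) = 8A_0$ of \cite{wan}.

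Next, write
\[ Z(k) = k\,\frac{\dd K'}{\dd k} = \frac{k^2K'-E'}{1-k^2}. \]
Setting $z = \sin^2 t$ and integrating once by parts gives
\[ I_{1/2} = \frac{2\bigl((1+k^2)K'-2E'\bigr)}{(1-k^2)^2} = \frac{2(K'+2Z)}{1-k^2}, \]
so that $J(\frac12) = 8\int_0^1 k^2(K'+2Z)^2 \, \dd k$. The differential equation of $K'$ reads $(1-k^2)\,\dd Z/\dd k = k(K'+2Z)$. It implies
\[ \frac{\dd}{\dd k}\Bigl( k(1-k^2)(K'^2 - 2K'Z + 2Z^2) \Bigr) = k^2(K'+2Z)^2 - (6k^2-1)K'^2. \]
The primitive vanishes at both endpoints. Therefore $J(\frac12) = 8(6A_2-A_0)$.

\begin{lem} \label{minimal}
The sequence $v(s) = J(s-\frac12)/J(-\frac12)$, $s \ge 0$, is a solution of
\begin{equation} \label{rec}
(2s+1)^3 u(s+1) - 4s(68s^2+3)\,u(s) + (2s-1)^3 u(s-1) = 0, \qquad s \ge 1.
\end{equation}
It satisfies $0 < v(s+1) \le v(s)/\lambda$, and
\[ v(0) = 1, \qquad v(1) = \frac{6A_2}{A_0} - 1 = 2 - \frac{9C_0}{A_0}. \]
\end{lem}

\begin{proof}
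The recurrence is obtained in \cite{cz} by creative telescoping; here is another argument. As $J(-\frac12)$ is finite, $J$ is bounded and continuous on $\re \nu \ge -\frac12$, and holomorphic in the interior. By Carlson's theorem, (\ref{aprec}) holds for all $\re\nu \ge \frac12$. Setting $\nu = s-\frac12$ gives (\ref{rec}).

The inequality follows from the bound on the integrand. The first value of $v(1)$ was computed above. The second follows from $3C_0 = A_0 - 2A_2$, which is a consequence of the elementary identities (\ref{p1}) and (\ref{p2}) below.
\end{proof}

From now on, a \textit{solution} is a sequence $u(0), u(1), \ldots$ satisfying (\ref{rec}). All implied constants and $o$-terms will be effective and independent of the solution.

\section{Arithmetic of the recurrence} \label{arith}

In this section $u$ is a solution with $u(0), u(1) \in \Z$, and $d_n$ is the least common multiple of $1, \ldots, n$.

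\subsection{Denominators}

A bound of the following kind is stated in \cite{cz}. We include a proof, based on the modular parametrization of Ap\'ery's differential operator (\cite{beu2}, \cite{fischler}). That result says the following. Let
\[ t = q\prod_{n\ge1} \frac{(1-q^n)^{12}(1-q^{6n})^{12}}{(1-q^{2n})^{12}(1-q^{3n})^{12}}, \qquad F = \prod_{n \ge 1}\frac{(1-q^{2n})^7(1-q^{3n})^7}{(1-q^n)^5(1-q^{6n})^5}, \]
and $\theta = t\,\dd/\dd t$. Then $F$, $F\log q$ and $F\log^2 q$ are annihilated by
\[ \mathcal{L} = \theta^3 - t(2\theta+1)(17\theta^2+17\theta+5) + t^2(\theta+1)^3. \]

\begin{lem} \label{den}
For $s \ge 1$ we have $d_{2s-1}^3\, u(s) \in \Z$.
\end{lem}

\begin{proof}
Put $U = \sum_{s\ge1} u(s)\,t^{s-1/2}$. The recurrence (\ref{rec}) says that
\[ 8\mathcal{L}U = u(1)\,t^{1/2} - u(0)\,t^{3/2}. \]
Let $z = q^{1/2}$. The product for $t$ shows that $t^{1/2} \in z + z^2\Z[[z]]$, so $\Z[[z]] = \Z[[t^{1/2}]]$. It also shows that $g = (q/t)\,\dd t/\dd q$ lies in $1+q\Z[[q]]$.

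Two third order operators with the same leading coefficient and the same three independent solutions are equal. Hence
\[ 8\mathcal{L}U = \frac{(1-34t+t^2)F}{g^3}\left(z\frac{\dd}{\dd z}\right)^3 \frac{U}{F}. \]
The first factor on the right is a unit of $\Z[[z]]$, and $U/F$ has no constant term. Thus $U = F\sum_{m \ge 1} b_m z^m/m^3$ with $b_m \in \Z$. Now expand in powers of $t^{1/2}$.
\end{proof}

\subsection{Differences}

Let $\Delta u(s) = u(s+1)-u(s)$. The recurrence (\ref{rec}) can be rearranged as
\begin{equation} \label{diffrec}
(2s+1)^3\Delta u(s) - (2s-1)^3\Delta u(s-1) = 256\,s^3u(s).
\end{equation}
The factor 256 forces the higher differences of $u$ to be divisible by large powers of 2.

\begin{lem} \label{twoadic}
For all $n, s \ge 0$,
\[ \ord_2 \Delta^n u(s) \ge \frac{13}{8}n - \log_2(n+1) - \frac52. \]
\end{lem}

\begin{proof}
We work in $\Q_2(\sqrt2)$ and put $\gamma = 2^{5/2}$. The order of a vector or matrix is the least order of its entries. By (\ref{diffrec}), we have $\Delta Y = XY$, where
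\[ Y(s) = \begin{pmatrix} u(s) \\ \gamma^{-1}(2s+1)^3\Delta u(s) \end{pmatrix}, \qquad X(s) = \gamma\begin{pmatrix} 0 & (2s+1)^{-3} \\ (2s+2)^3 & \gamma(2s+2)^3(2s+1)^{-3} \end{pmatrix}. \]
The entries of $X/\gamma$ are power series in $2s$ with integral coefficients. Also, $\Delta^j(s^i)/j!$ takes integer values at the integers, and vanishes for $i<j$. Therefore
\[ \ord_2 \frac{\Delta^jX(k)}{j!} \ge \frac52 + j \qquad (j,k \ge 0). \]

Put $y_n = \Delta^nY(0)/n!$. The Leibniz rule for differences gives
\[ (n+1)\,y_{n+1} = \sum_{k=0}^n \frac{\Delta^{n-k}X(k)}{(n-k)!}\, y_k. \]
So the numbers $e_n = \min_{k \le n}(\ord_2 y_k - k)$ satisfy $e_0 \ge -\frac52$ and
\[ e_{n+1} \ge e_n - \max\bigl(0,\ \ord_2(n+1) - \tfrac32\bigr). \]
Since
\[ \sum_{m=1}^n \max\bigl(0,\ \ord_2 m - \tfrac32\bigr) = \frac12\left\lfloor \frac n4 \right\rfloor + \sum_{i \ge 3}\left\lfloor \frac{n}{2^i} \right\rfloor \le \frac{3n}{8}, \]
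we obtain $\ord_2 y_n \ge \frac58 n - \frac52$. As $\ord_2 n! \ge n - \log_2(n+1)$, the lemma holds for $s=0$.

For general $s$, use $\Delta^nu(s) = \sum_i \binom si \Delta^{n+i}u(0)$ and note that the bound increases with $n$.
\end{proof}

\section{An interpolation determinant} \label{determinant}

\begin{dfn}
For a solution $u$ and an integer $h \ge 1$, let $D_h(u)$ be the $2h\times 2h$ determinant whose row $s$, for $1 \le s \le 2h$, is
\[ \left( \binom s0 u(s), \ \ldots, \ \binom{s}{h-1}u(s), \ \binom s0 u(s+1), \ \ldots, \ \binom{s}{h-1}u(s+1) \right). \]
\end{dfn}

\subsection{Non-vanishing}

\begin{prop} \label{nonzero}
Let $H$ be a sufficiently large integer. For every non-zero rational solution $u$, there is an $h$ with $H \le h \le 26H/25$ and $D_h(u) \ne 0$.
\end{prop}

\begin{proof}
Let $H_1 = \lfloor 26H/25 \rfloor$, and suppose that $D_h(u) = 0$ for $H \le h \le H_1$. For each such $h$ there is a non-zero pair $(P_h,Q_h)$ of rational polynomials of degree less than $h$ with
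\[ P_h(s)u(s) + Q_h(s)u(s+1) = 0 \qquad (1 \le s \le 2h). \]
By (\ref{rec}), $u(s)$ and $u(s+1)$ are never both zero. So $P_hQ_{h+1} - P_{h+1}Q_h$ vanishes at $1, \ldots, 2h$. Its degree is less than $2h$, and hence it is zero. Thus all the pairs are polynomial multiples of a single coprime pair $(P,Q)$, with $d = \max(\deg P, \deg Q) < H$.

Let $\mathcal{G}$ be the set of $s \in \{1, \ldots, 2H_1\}$ with $P(s)u(s)+Q(s)u(s+1) = 0$. The multiplier for $h = H_1$ has degree less than $H_1-d$, so $|\mathcal{G}| > H_1+d$.

We claim that for $j \ge 1$, at most $2d+3j$ values of $s$ have both $s$ and $s+j$ in $\mathcal{G}$. Iterating (\ref{rec}) gives
\[ \prod_{i=1}^j \bigl(s+i+\tfrac12\bigr)^3 \begin{pmatrix} u(s+j) \\ u(s+j+1)\end{pmatrix} = T_j(s) \begin{pmatrix} u(s) \\ u(s+1)\end{pmatrix}, \]
where $T_j(s)$ is a polynomial matrix of degree $3j$ with leading coefficient $T^j$, and $T = \left(\begin{smallmatrix} 0 & 1 \\ -1 & 34 \end{smallmatrix}\right)$. If $s$ and $s+j$ lie in $\mathcal{G}$, then $s$ is a root of
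\[ \bigl( P(s+j), \ Q(s+j) \bigr)\, T_j(s) \begin{pmatrix} Q(s) \\ -P(s) \end{pmatrix}. \]
The eigenvalues $\lambda^{\pm j}$ of $T^j$ are irrational, so $T^j$ has no rational eigenvector. This polynomial therefore has degree exactly $2d+3j$, which proves the claim.

Take $k = \lfloor\sqrt H\rfloor$. The function $n \mapsto |\mathcal{G} \cap \{n-k, \ldots, n-1\}|$ has sum $k|\mathcal{G}|$ and is supported on at most $2H_1+k$ integers. By the Cauchy--Schwarz inequality and the claim,
\[ k^2|\mathcal{G}|^2 \le (2H_1+k)\bigl( k|\mathcal{G}| + k^2(2d+3k) \bigr). \]
Hence $(H_1+d)^2 \le 4dH_1 + O(H^{3/2})$, that is, $(H_1-d)^2 = O(H^{3/2})$. This is false for large $H$, because $H_1 - d \ge H/25$.
\end{proof}

\subsection{A lower bound} \label{lower}

\begin{prop} \label{low}
Let $u$ be a solution with $u(0), u(1) \in \Z$. If $D_h(u) \ne 0$, then
\[ \log|D_h(u)| \ge \left( \frac{13}{8}\log 2 - 12 + \frac{71}{105} \right)h^2 - o(h^2). \]
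In particular, $\log|D_h(u)| \ge -10.198\,h^2$ when $h$ is large.
\end{prop}

\begin{proof}
We bound each term of $\log|D_h(u)| = \sum_p \ord_p D_h(u)\cdot\log p$ from below.

\smallskip
\textit{The prime $2$.} By unimodular row operations, we may replace the values of each column at $s = 1, \ldots, 2h$ by its differences of orders $n = 0, \ldots, 2h-1$ at $s=1$. The Leibniz rule writes the $n$th difference of $\binom sa u(s)$, or of $\binom sa u(s+1)$, as an integer combination of differences of $u$ with orders between $n-a$ and $n$. By Lemma \ref{twoadic}, it has $2$-adic order at least $\frac{13}{8}(n-a) - O(\log h)$.

In each term of the determinant, every $n<2h$ occurs once and every $a<h$ occurs twice. So the values of $n-a$ add up to $h(2h-1) - h(h-1) = h^2$, and
\begin{equation} \label{at2}
\ord_2 D_h(u) \ge \frac{13}{8}h^2 - O(h\log h).
\end{equation}

\smallskip
\textit{Very small and very large primes.} By Lemma \ref{den}, multiplication by $d_{4h+1}^3$ makes every entry an integer. Thus primes $p > 4h+1$ contribute non-negative terms, and the odd primes with $p^2 \le 4h+1$ contribute at least $-O(h^{3/2}\log h)$ in total.

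\smallskip
\textit{The remaining primes.} Fix an odd $p$ with $p \le 4h+1 < p^2$. Then $p^3u(s) \in \Z_p$ for all $s \le 2h+1$. The rows with $2s+1<p$ are $p$-integral. We set aside the rows with $p \mid 2s+1$, of which there are at most $2h/p+1$. Call the other rows \textit{ordinary}. There are at most $2h-p/2+1$ ordinary rows, and their indices have the form
\[ s = \sigma_k + j, \qquad \sigma_k = \frac{p+1}{2} + pk, \qquad k \ge 0, \quad 0 \le j \le p-2. \]
We study how such a row depends on $k$ when $j$ is fixed.

Define $f_j \in \Z_p[[x]]$, for $-1 \le j \le p-1$, by $f_{-1}=0$, $f_0=1$ and
\[ (2s+1)^3f_{j+1} - 4s(68s^2+3)f_j + (2s-1)^3f_{j-1} = 0, \qquad s = \sigma_0+j+x. \]
This is possible because $2(\sigma_0+j)+1$ is prime to $p$ for $0 \le j \le p-2$. Now $p$ divides $2\sigma_k-1$. Hence in (\ref{rec}) at $s = \sigma_k$, the last term $(2\sigma_k-1)^3u(\sigma_k-1)$ lies in $\Z_p$. By induction on $j$,
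\begin{equation} \label{cong}
u(\sigma_k+j) \equiv u(\sigma_k)\,f_j(pk) \pmod{\Z_p}, \qquad 0 \le j \le p-1.
\end{equation}

Next, for $a<h$ we have $\ord_p a! = \lfloor a/p\rfloor$, and at least $\lfloor a/p \rfloor$ of the integers $\sigma_0+j-i$, $0 \le i<a$, are multiples of $p$. Therefore
\[ \binom{\sigma_k+j}{a} = \frac{1}{a!}\prod_{i=0}^{a-1}(\sigma_0+j-i+pk) \]
is a polynomial in $k$ of degree $\lfloor a/p\rfloor$ times a polynomial in $pk$, both with coefficients in $\Z_p$. Put $m = \lfloor h/p \rfloor$. Together with (\ref{cong}), this shows that row $\sigma_k+j$ is congruent modulo $\Z_p^{2h}$ to
\[ u(\sigma_k)\sum_{l \ge 0} k^l R_{j,l}, \qquad R_{j,l} \in p^{\max(0,\,l-m)}\,\Z_p^{2h}, \]
where the vectors $R_{j,l}$ do not depend on $k$.

Let $\Gamma$ be the subgroup of $(\Q_p/\Z_p)^{2h}$ generated by the ordinary rows; it is killed by $p^3$. For $i = 1,2,3$, the group $p^{3-i}\Gamma$ lies in the group generated by the vectors $p^{-i}R_{j,l}$ with $l<m+i$. There are $(p-1)(m+i) \le h+ip$ of these vectors. A subgroup of a finite abelian group needs no more generators than the group itself, so
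\[ \dim_{\mathbb{F}_p} \bigl( p^{3-i}\Gamma/p^{4-i}\Gamma \bigr) \le \min(2h-p/2+1,\ h+ip). \]
The sum of these three dimensions is $\ord_p|\Gamma|$.

The lattice generated by $\Z_p^{2h}$ and all the rows contains $\Z_p^{2h}$ with index at most $|\Gamma|\,p^{3(2h/p+1)}$. Hence
\[ -\ord_p D_h(u) \le \sum_{i=1}^3 \min(2h-p/2,\ h+ip) + O(h/p). \]
We multiply by $\log p$ and sum. By the prime number theorem, the result is at most $o(h^2)$ plus $h^2$ times
\[ \sum_{i=1}^3 \int_0^4 \min\Bigl(2-\frac x2,\ 1+ix\Bigr)\dx = \sum_{i=1}^3\Bigl(4 - \frac{1}{2i+1}\Bigr) = 12 - \frac{71}{105}. \]
Combined with (\ref{at2}), this proves the bound. The constant is $-10.19744\ldots$.
\end{proof}

\section{The continued fraction in the complex plane} \label{upper}

\subsection{Analytic continuation}

Let $\rho(s) = v(s+1)/v(s)$, with $v$ as in Lemma \ref{minimal}. The recurrence (\ref{rec}) becomes $\rho(s-1) = \Phi_s(\rho(s))$, where
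\[ \Phi_s(z) = \frac{(2s-1)^3}{4s(68s^2+3) - (2s+1)^3z}. \]
We now allow $s$ to be complex. If $|s| \ge \frac12$ and $|z| \le 1$, then $|2s\pm1|^3 \le 64|s|^3$, and the denominator has modulus at least $(272-48-64)|s|^3 = 160|s|^3$. So in this range,
\begin{equation} \label{contract}
|\Phi_s(z)| \le \frac25, \qquad \left| \frac{\dd\Phi_s}{\dd z} \right| \le \frac{4}{25}.
\end{equation}

Define rational functions of $y$ by $\rho_0 = 0$ and
\[ \rho_m(y) = \Phi_{y+1}\circ\cdots\circ\Phi_{y+m}(0). \]
For integers $s \ge 0$ we have $0<\rho(s)<1$, so (\ref{contract}) gives $|\rho(s)-\rho_m(s)| \le (4/25)^m$. The case $s=0$ identifies $v(1)$ with the continued fraction $\xi$ of (\ref{cf}).

As $|s| \to \infty$, the map $\Phi_s$ and its derivative converge uniformly on the unit disc to those of $z \mapsto 1/(34-z)$. This map has the fixed point $1/\lambda$, where its derivative is $\lambda^{-2} = e^{-7.0509\ldots}$. It follows that $\rho(s) \to 1/\lambda$, and so
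\begin{equation} \label{size}
v(s) = \lambda^{-s+o(s)}.
\end{equation}

\begin{lem} \label{tail}
If $|y+j| \ge \frac12$ for $1 \le j \le m+1$, then
\[ |\rho_{m+1}(y)-\rho_m(y)| = O(e^{-7.04\,m}), \]
with an absolute implied constant.
\end{lem}

\begin{proof}
Choose a small $\delta>0$, and then a large $R$, so that whenever $|s| \ge R$ we have $|\dd\Phi_s/\dd z| \le e^{-7.04}$ on the disc $V = \{|z-1/\lambda| \le \delta\}$, and also $|\Phi_s(1/\lambda)-1/\lambda| \le \delta/2$. For such $s$ and for $|z| \le 1$,
\[ |\Phi_s(z)-1/\lambda| \le \tfrac{4}{25}|z-1/\lambda| + \delta/2. \]
Hence these maps send $V$ into itself. Moreover, there is a constant $m_0$ such that any composite of $m_0$ of them sends the unit disc into $V$.

The indices $j$ with $|y+j|<R$ form an interval of at most $2R+1$ integers. Apply the chain rule to $\Psi = \Phi_{y+1}\circ\cdots\circ\Phi_{y+m}$ at any point of the unit disc. All but at most $2m_0+2R+1$ of the $m$ factors have modulus at most $e^{-7.04}$, and the rest have modulus at most 1. The lemma follows, since $\rho_{m+1}(y)-\rho_m(y) = \Psi(\Phi_{y+m+1}(0)) - \Psi(0)$.
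\end{proof}

\subsection{Reduction to a Hankel determinant}

Put
\[ \Pi(y) = \prod_{j=1}^{2h}(y-j), \qquad c_s = \operatorname*{Res}_{y=s}\frac{1}{\Pi(y)} = \frac{(-1)^s}{(s-1)!\,(2h-s)!}. \]
For a solution $u$ that does not vanish at $1, \ldots, 2h$, and a polynomial $g$, define
\[ \Lambda_u(g) = \sum_{s=1}^{2h} c_s\, g(s)\,\frac{u(s+1)}{u(s)}. \]
We shall also use the \textit{Laguerre polynomials} $L_a$, given by
\begin{equation} \label{lag}
\sum_{a \ge 0} L_a(z)w^a = \frac{1}{1-w}\exp\left(\frac{-zw}{1-w}\right).
\end{equation}
Let $\ell_a(y) = L_a(-19y/2)$. This polynomial has degree $a$ and leading coefficient $(19/2)^a/a!$.

The next identity is a form of Jacobi's classical formula for rational interpolation.

\begin{lem} \label{jacobi}
We have
\[ D_h(u) = \pm \left(\frac{2}{19}\right)^{h(h-1)} \prod_{s=1}^{2h}u(s) \ \prod_{j=0}^{2h-1} j! \ \det\bigl( \Lambda_u(\ell_a\ell_b) \bigr)_{0 \le a,b<h}. \]
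\end{lem}

\begin{proof}
Divide row $s$ of the matrix by $u(s)$, and replace $\binom sa$ by $s^a$. The replacement multiplies the determinant by $\prod_{a<h}a!^2$.

Now multiply on the left by the matrix $(c_s s^b)$, with rows $0 \le b<2h$ and columns $1 \le s \le 2h$. By Vandermonde's formula, its determinant is $\pm 1/\prod_{j<2h}j!$. The sum $\sum_s c_s s^n$ is $0$ for $0 \le n \le 2h-2$, and is $1$ for $n = 2h-1$. So in the product, the upper left $h\times h$ block is zero, the lower left block has determinant $\pm1$, and the upper right block is $(\Lambda_u(y^{a+b}))$.

Finally, passing from the basis $y^a$ to the basis $\ell_a$ multiplies the determinant of the last block by $(19/2)^{h(h-1)}/\prod_{a<h}a!^2$.
\end{proof}

\begin{lem} \label{entries}
Uniformly for $0 \le a,b<h$, we have $|\Lambda_v(\ell_a\ell_b)| \le e^{o(h)}/(2h)!$.
\end{lem}

\begin{proof}
Write $g = \ell_a\ell_b$. Let $S$ be the half-strip $\re y \le 0$, $|\im y| \le 1$, and let $S_m$ be the part of $S$ with $\re y \ge -m-2$. By Lemma \ref{tail}, the rational function $\rho_{m+1}-\rho_m$ is $O(e^{-7.04\,m})$ on and outside the boundary of $S_m$. Since $g/\Pi = O(y^{-2})$ at infinity, the residue theorem gives
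\[ \Lambda_v(g) = \sum_{m\ge0}\sum_{s=1}^{2h} c_s\,g(s)\bigl(\rho_{m+1}(s)-\rho_m(s)\bigr) = -\sum_{m \ge 0}\frac{1}{2\pi i}\oint_{\partial S_m}\frac{g\,(\rho_{m+1}-\rho_m)}{\Pi}\,\dd y. \]

For $y \in S$, put $x = -\re y$. On $S_m$ we have $e^{-7m} \le e^{14}e^{-7x}$, and the perimeter of $S_m$ is $2m+8$. Also
\[ |\Pi(y)| \ge (2h)!\,e^{\phi(x)}, \qquad \phi(x) = \sum_{j=1}^{2h}\log\Bigl(1+\frac xj\Bigr). \]
As $\sum_m (2m+8)e^{-0.04\,m}$ converges, it is enough to show that
\begin{equation} \label{sup}
|g(y)|\,e^{-7x-\phi(x)} \le e^{o(h)} \qquad (y \in S).
\end{equation}

Let $0<r<1$. On the circle $|w|=r$, the real part of $-w/(1-w)$ is at most $r/(1+r)$. So Cauchy's estimate applied to (\ref{lag}) yields
\begin{equation} \label{lagbound}
|g(y)| \le \kappa(r)\, r^{-2h}\exp\left(\frac{19\,r\,x}{1+r}\right) \qquad (y \in S),
\end{equation}
where $\kappa(r)$ depends only on $r$.

The function $\phi$ is increasing and concave, and $\phi(0)=0$. By Stirling's formula,
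\[ \phi(h/2) = \frac h2\log\frac{5^5}{4^4} + O(\log h). \]
This is at least $5h/4$ for large $h$, because $5^5/4^4 > 12.2 > e^{5/2}$.

If $x \le h/2$, concavity gives $7x+\phi(x) \ge 19x/2$. Then (\ref{lagbound}) bounds the left side of (\ref{sup}) by $\kappa(r)r^{-2h}$, and $r$ may be taken arbitrarily close to 1.

If $x \ge h/2$, we take $r = 7/12$, for which $19r/(1+r) = 7$. The left side of (\ref{sup}) is then at most $\kappa(7/12)\,(12/7)^{2h}e^{-5h/4}$. This is bounded, since $(12/7)^2<3<e^{5/4}$.
\end{proof}

\subsection{An upper bound}

\begin{prop} \label{up}
Let $u$ be a solution with $u(0) = 1$ and $|u(1)-\xi| \le e^{-23.5\,h}$. Then
\[ \log|D_h(u)| \le -\left(2\log\lambda + 1 + \log\frac{19}{2}\right)h^2 + o(h^2). \]
In particular, $\log|D_h(u)| \le -10.302\,h^2$ when $h$ is large.
\end{prop}

\begin{proof}
We first check that Lemma \ref{entries} holds with $u$ in place of $v$. (For irrationality alone, only the case $u=v$ is needed.)

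Put $\varepsilon = |u(1)-\xi|$. The transition matrices of (\ref{rec}) converge to a matrix with spectral radius $\lambda$, so $|u(s)-v(s)| \le \varepsilon\lambda^{s+o(s)}$. By (\ref{size}),
\[ |u(s)/v(s)-1| \le \varepsilon\lambda^{4h}e^{o(h)} \qquad (s \le 2h+1). \]
The right side tends to zero. Hence these $u(s)$ are non-zero, and a bound of the same form holds for $|u(s+1)/u(s)-\rho(s)|$ when $s \le 2h$.

Cauchy's estimate for (\ref{lag}) on $|w| = 1/20$ gives $|\ell_a(s)| \le \frac{20}{19}(20e)^h$ for $a<h$ and $1 \le s \le 2h$. Also $\sum_s|c_s| = 2^{2h-1}/(2h-1)!$. Therefore
\[ |\Lambda_u(\ell_a\ell_b)-\Lambda_v(\ell_a\ell_b)| \le \varepsilon\,\bigl(4\lambda^4(20e)^2\bigr)^h\frac{e^{o(h)}}{(2h)!} \le \frac{e^{o(h)}}{(2h)!}, \]
because $\log(4\lambda^4(20e)^2) = 23.479\ldots$.

So the Hankel determinant in Lemma \ref{jacobi} has modulus at most $e^{o(h^2)}/(2h)!^h$. By (\ref{size}) and Stirling's formula,
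\[ \prod_{s=1}^{2h}|u(s)| = \lambda^{-2h^2+o(h^2)}, \qquad \frac{1}{(2h)!^h}\prod_{j=0}^{2h-1}j! = e^{-h^2+O(h\log h)}. \]
Lemma \ref{jacobi} now gives the bound. The constant is $-10.30228\ldots$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorems \ref{main} and \ref{modular}]
Suppose that $|C_0/A_0 - M/N| \le N^{-500}$ with $N$ large. We do not assume that $M$ and $N$ are coprime, so this covers the possibility that $C_0/A_0$ is rational.

Let $u$ be the solution with $u(0)=1$ and $u(1) = 2-9M/N$. By Proposition \ref{nonzero}, there is an $h$ with
\[ 20\log N \le h \le 21\log N, \qquad D_h(u) \ne 0. \]
By Lemma \ref{minimal}, $|u(1)-\xi| \le 9N^{-500} \le e^{-23.5\,h}$, so Proposition \ref{up} applies to $u$. Proposition \ref{low} applies to $Nu$, and $D_h(Nu) = N^{2h}D_h(u)$. Hence
\[ -10.198\,h^2 \le 2h\log N + \log|D_h(u)| \le 0.1\,h^2 - 10.302\,h^2 = -10.202\,h^2. \]
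This contradiction proves Theorem \ref{main}. Theorem \ref{modular} then follows from (\ref{cf}).
\end{proof}

\section{Integration by parts} \label{parts}

\subsection{Table for products of two complementary integrals}

The functions
\[ x^{n+1}(1-x^2)K'^2, \qquad x^{n+1}(K'-E')^2, \qquad x^{n+1}(1-x^2)K'E' \]
vanish at both ends of $(0,1)$. Following \cite{wan}, we integrate their derivatives, using
\[ \frac{\dd K'}{\dx} = \frac{x^2K'-E'}{x(1-x^2)}, \qquad \frac{\dd E'}{\dx} = \frac{x(K'-E')}{1-x^2}. \]
For all $n \ge 0$, this produces
\begin{align}
(n+1)(A_n - A_{n+2}) - 2B_n &= 0, \label{p1} \\
(n+1)A_n - 2(n+2)B_n + (n+3)C_n &= 0, \label{p2} \\
A_{n+2} + (n+1)B_n - (n+3)B_{n+2} - C_n &= 0. \label{p3}
\end{align}
Eliminating the $B$'s and $C$'s gives Wan's recurrence
\begin{equation} \label{wanrec}
(n+1)^3A_{n+2} - 2n(n^2+1)A_n + (n-1)^3A_{n-2} = 0, \qquad n \ge 2.
\end{equation}

\begin{thm} \label{complete}
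Every $\Q$-linear relation among the even moments of $K'^2$, $K'E'$ and $E'^2$ is a linear combination of the relations (\ref{p1}), (\ref{p2}), (\ref{p3}) with $n$ even. These moments span a $\Q$-vector space of dimension exactly $2$.
\end{thm}

\begin{proof}
By means of (\ref{p1}), (\ref{p2}) and (\ref{wanrec}), any relation reduces to one of the form $\alpha A_0 + \beta A_2 = 0$. Since $3C_0 = A_0-2A_2$, Theorem \ref{main} forces $\alpha=\beta=0$.
\end{proof}

Thus, for these moments, no search can find a relation beyond those given by integration by parts, whatever the degree or the size of the coefficients.

\subsection{Individual moments}

Let $K_n = \int_0^1 x^nK(x)^2\,\dx$. It is shown in \cite{wan} that $K_n$ satisfies (\ref{wanrec}) with right hand side 2, and that
\begin{equation} \label{init}
K_0 = \frac{A_0}2, \quad K_1 = A_1 = \frac74\zeta(3), \quad A_3 = \frac78\zeta(3)-\frac14, \quad K_3 = \frac78\zeta(3)+\frac14.
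\end{equation}
We need one more initial value. It is equivalent to Conjecture 1 in the January 2011 preprint of \cite{wan}. We include a short proof, without claiming priority.

\begin{lem} \label{k2}
We have $K_2 = 1 + A_2/2$.
\end{lem}

\begin{proof}
Put $c = \int_0^1 (K(x)^2-\pi^2/4)\,x^{-2}\,\dx - \pi^2/4$. The function $(K(z)^2-\pi^2/4)/z^2$ is holomorphic in the upper half-plane and at $0$. It is $O(z^{-2})$ at infinity, and has only logarithmic singularities at $\pm1$. Hence its integral along the real line vanishes. Take real parts, and use $K(1/x+i0) = x(K(x)+iK'(x))$ for $0<x<1$. The result is $c + K_2 - A_2 = 0$.

On the other hand, integrating
\[ \frac{\dd}{\dx}\,\frac{E^2 + (E-(1-x^2)K)^2}{x} = \Bigl(x^2-\frac1{x^2}\Bigr)K^2 \]
over $(\varepsilon,1)$ and letting $\varepsilon \to 0$ gives $K_2 - c = 2$. Now add the two equations.
\end{proof}

\begin{thm} \label{individual}
No two of the even moments $A_0, A_2, A_4, \ldots$ are related by a rational factor. Moreover, for every integer $n \ge 0$, with at most one exception, both
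\[ \int_0^1 x^nK(x)^2\,\dx \qquad \text{and} \qquad \int_0^1 x^nK'(x)^2\,\dx \]
are irrational.
\end{thm}

\begin{proof}
Let $y_n$ be any real sequence satisfying (\ref{wanrec}), with $n$ of fixed parity. Then $(n+1)^3(y_{n+2}A_n - y_nA_{n+2})$ does not depend on $n$. Since $A_n>0$, the sequence $y_n/A_n$ is either constant or strictly monotonic. In particular, if $y$ is not identically zero, then it vanishes at most once.

For even $n$, write $A_n = \alpha_nA_0+\beta_nA_2$, where $\alpha$ and $\beta$ are independent rational sequences satisfying (\ref{wanrec}). No non-trivial combination of $\alpha$ and $\beta$ vanishes twice, so the vectors $(\alpha_n,\beta_n)$ are pairwise linearly independent. As $A_2/A_0$ is irrational, the first assertion follows. Hence at most one even moment $A_n$ is rational.

For odd $n$, we have $A_n \in \Q + y_n\zeta(3)$, where $y$ satisfies (\ref{wanrec}) with $y_1 = \frac74$ and $y_3 = \frac78$. By (\ref{init}), $y_3/A_3 > y_1/A_1 > 0$. So every $y_n$ is a positive rational number, and $A_n$ is irrational by Ap\'ery's theorem.

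Finally, (\ref{init}), Lemma \ref{k2} and the recurrences show that $K_n - A_n/2$ is rational for even $n$, and that $K_n-A_n$ is rational for odd $n$.
\end{proof}

\begin{remark} \rm
Let $W_4(n)$ be the $n$th moment of the distance reached by a planar random walk with four unit steps in uniformly random directions. By \cite{walks} and \cite{wan},
\[ W_4(-1) = \frac{4}{\pi^3}A_0, \qquad W_4(1) = \frac{16}{\pi^3}(A_0-3A_2). \]
Hence $W_4(1)/W_4(-1) = 2-2\xi = 1.99294\ldots$ is irrational.
\end{remark}

\subsection{Remaining questions and conclusion}

We have not excluded the possible exception in Theorem \ref{individual}. In particular, we do not prove that $K_0 = 4L(f,3)$ is itself irrational. Nor does Theorem \ref{complete} cover relations which mix even and odd moments.

The imaginary period and quasiperiod of $f$ have a continued fraction similar to (\ref{cf}) (\cite{cz}). There the role of $\lambda$ is played by the number 2, which is too small for our estimates.

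The exponent 500 was chosen to keep the argument short. It can be lowered, for instance by retaining the integer part $m = \lfloor h/p\rfloor$ in the proof of Proposition \ref{low}.

\end{document}
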